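\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovl}[1]{\overline{#1}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A necessary and sufficient geometric condition for the
observability of waves with time-dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
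\maketitle

\begin{abstract}
We determine the open space-time domains from which the wave equation on a
closed Riemannian manifold of dimension at least two is stably observable
for every bounded time-dependent potential. The condition is obtained from
the geometric control condition by replacing rays with webs. These are
closed sets that include all networks of ray segments in which each segment
ends on another one.

We prove that the condition is equivalent to the existence of a Carleman
weight. If it fails, then for any compact part of the domain there is a
smooth real potential for which a nonzero smooth wave vanishes on that
part. Thus the convexity hypothesis of the Carleman method is necessary, and
that method gives the optimal time.

As consequences, a fixed domain works in large time if and only if its
complement carries a strictly convex function. The critical time for
observation outside a convex body is twice its circumradius, instead of its
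diameter. A small ball moving slowly never works, even if it catches all
rays.

\medskip
\noindent\textbf{Keywords:} wave equation, geometric control condition,
time-dependent potential, Carleman weight, unique continuation.

\noindent\textbf{AMS classification:} 35L05, 35A02, 93B07, 93B05.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main result}

\subsection{Framework}

Two methods dominate the study of observability for waves. The first is
microlocal. It goes back to J.~Rauch and M.~Taylor \cite{RT} and to
C.~Bardos, G.~Lebeau, and J.~Rauch \cite{BLR}, and it leads to the Geometric
Control Condition (GCC): every ray must enter the observation domain. This
condition is also necessary for a stable form of observability \cite{BG}.
J.~Le~Rousseau, G.~Lebeau, P.~Terpolilli, and E.~Tr\'elat \cite{LLTT}
extended it to domains that vary with time, under the name $t$-GCC. They
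stress that their argument requires time-independent coefficients. Indeed,
propagation along rays leaves a finite-dimensional space of invisible
solutions, which they remove by letting $\p_t$ act on it. Coefficients that
are analytic in time can be handled by the uniqueness theorems of
\cite{Tataru,RZ}; see \cite{LL}.

The second method uses multipliers \cite{Lions} or Carleman estimates; see,
e.g., \cite{LTY,Zhang,FYZ,DZZ,Shao}. It applies to the equation
\[
\p_t^2u-\triangle_g u+V(t,x)u=0
\]
with an arbitrary bounded potential. This generality is needed for
semilinear problems, where $V$ depends on an unknown solution. In exchange,
one assumes that there is a weight function which is convex along all rays
outside the observation domain. This hypothesis is more restrictive than the
GCC (compare \cite{Miller}), and it gives longer times.

\medskip
How much of this hypothesis is required by the equation? For local
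uniqueness across a hypersurface, the role of convexity is well understood.
L.~H\"ormander's theorem \cite[Chapter 28]{H4} gives uniqueness under strong
pseudoconvexity. If pseudoconvexity fails strictly, S.~Alinhac and
M.~S.~Baouendi \cite{Alinhac,AB} construct smooth complex potentials for
which local uniqueness fails; see also \cite{Kumanogo,H75,GS}. At the global
level, Z.~Liao, Q.~L\"u, and X.~Zhang \cite{LLZ} recently found a bounded
domain, an observation set satisfying the GCC, and a smooth real potential
for which a nonzero wave is invisible. The GCC is therefore not the right
condition. To our knowledge, the right one has not been identified. The local
results do not provide it: a weight can fail to exist for global reasons,
without any hypersurface being singled out.

\medskip
In the present article we identify this condition on closed manifolds, for
arbitrary open space-time domains. We show that when no Carleman weight
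exists, the complement of the observation domain contains a geometric
obstruction, which we call a web. We then show that every neighborhood of
every web contains the support of a solution, for a suitable smooth real
potential. Hence, for time-dependent potentials, Carleman estimates give the
sharp geometry and the sharp time.

The simplest web is a ray. The next is a pinwheel of ray segments, each of
which stops on the following one. A pinwheel need not contain a whole ray,
yet a potential can hand a wave over from each segment to the next.

\subsection{Setting}

Let $(M,g)$ be a smooth compact connected Riemannian manifold without
boundary, of dimension $d\geq2$. We set
\[
\square=\p_t^2-\triangle_g,\qquad
\langle d\alpha,d\beta\rangle=\p_t\alpha\,\p_t\beta-g(\nabla\alpha,\nabla\beta).
\]
For $T>0$ and $V\in L^\infty((0,T)\times M)$, possibly complex-valued, we
consider
\begin{equation}\label{wave}
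\square u+Vu=0,\qquad (u,\p_tu)_{|t=0}=(u^0,u^1)\in L^2(M)\times H^{-1}(M).
\end{equation}
The solution belongs to $C([0,T];L^2)\cap C^1([0,T];H^{-1})$.

A \emph{ray} is a curve $t\mapsto(t,x(t))$, where $x(\cdot)$ is a geodesic of
unit speed. A \emph{segment} is its restriction to a compact interval of
positive length. A vector is \emph{null} if it is a nonzero multiple of some
$(1,e)$ with $|e|=1$. Distances, norms, and Hessians on $\R\times M$ are those
of the product Riemannian metric.

\subsection{Observability}

We say that \eqref{wave} is observable on a set $Q\subset(0,T)\times M$ if
\begin{equation}\label{obs}
\|(u^0,u^1)\|_{L^2\times H^{-1}}^2\leq C\iint_Q|u|^2\,dx_g\,dt
\end{equation}
for all solutions.

\subsubsection{Convexity along rays and webs}

A smooth real function $\varphi$ is \emph{strictly ray-convex} at a point if
$\Hess\varphi(v,v)>0$ for every null vector $v$ at that point. This is an open
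condition. The functions $t^2$ and $e^{\pm t}$ satisfy it everywhere.

\begin{definition}\label{def:web}
Let $J$ be a bounded open interval. A \emph{web} over $J$ is a nonempty,
relatively closed set $F\subset J\times M$ with the following property. If
$z\in F$ and $\chi$ is strictly ray-convex at $z$, then $\chi_{|F}$ does not
have a local maximum at $z$.
\end{definition}

\begin{remark}\label{rem:web}
\begin{enumerate}
\item Suppose that $F$ is nonempty and relatively closed, and that each of its
points is an interior point of a segment contained in $F$. Then $F$ is a web.
This covers rays. It also covers finite unions of segments whose endpoints
lie either outside $J\times M$ or in the interior of another segment of the
family.
\item A web meets $\{t_0\}\times M$ for every $t_0\in J$. Otherwise, maximize
$e^t$ on $F\cap\{t\leq t_0\}$ or $e^{-t}$ on $F\cap\{t\geq t_0\}$.
\item If $F$ is a web and $\chi_{|F}$ has a local maximum at $z$, there is a
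null vector $v$ at $z$ with
\begin{equation}\label{tangent}
d\chi\cdot v=0,\qquad\Hess\chi(v,v)\leq0 .
\end{equation}
Indeed, assume that there is none, and that $\chi(z)=0$. Then $\chi+A\chi^2$
is strictly ray-convex at $z$ for large $A$, and still has a local maximum on
$F$ at $z$.
\end{enumerate}
\end{remark}

\subsubsection{A geometric control condition for webs}

\begin{definition}
Let $Q$ be an open subset of $(0,T)\times M$, and let $K$ be the closure of
$((0,T)\times M)\setminus Q$ in $[0,T]\times M$.

We say that $(Q,T)$ satisfies the \emph{web Geometric Control Condition}
($w$-GCC) if every web over $(0,T)$ meets $Q$.

A \emph{Carleman weight} for $(Q,T)$ is a function
$\varphi\in C^\infty([0,T]\times M)$ that is strictly ray-convex at every
point of $K$ and satisfies
\[
\varphi<0\ \text{ on }K\cap\{t=0\text{ or }t=T\},\qquad
\varphi>0\ \text{ on }K\cap\{t=T/2\}.
\]
\end{definition}

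Since rays are webs, the $w$-GCC implies the $t$-GCC.

\subsection{Main result}

\begin{theorem}\label{main}
Let $Q$ be an open subset of $(0,T)\times M$. The following statements are
equivalent.
\begin{enumerate}
\item[(a)] $(Q,T)$ satisfies the $w$-GCC.
\item[(b)] There is a Carleman weight for $(Q,T)$.
\item[(c)] There is a compact set $Q'\subset Q$ on which \eqref{wave} is
observable for every $V\in L^\infty((0,T)\times M)$. The constant can be taken
to depend on $V$ only through a bound on $\|V\|_{L^\infty}$.
\item[(d)] There is a compact set $Q'\subset Q$ such that, for every real
$V\in C^\infty([0,T]\times M)$, the only smooth solution of \eqref{wave}
vanishing on $Q'$ is zero.
\end{enumerate}
\end{theorem}

The sufficiency of (b) is classical in substance. The new point is its
necessity, which rests on the second part of the next theorem.

\begin{theorem}\label{support}
Let $J$ be a bounded open interval.
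\begin{enumerate}
\item If $V\in L^\infty(J\times M)$ and $u\in H^1(J\times M)$ is a nonzero
solution of $\square u+Vu=0$, then $\supp u$ is a web over $J$.
\item Conversely, let $F$ be a web over $J$, let $U\subset J\times M$ be an
open neighborhood of $F$, and let $I\subset J$ be a compact interval. Then
there are real functions $u,V\in C^\infty(I\times M)$, both supported in $U$,
such that
\[
\square u+Vu=0,\qquad F\cap(I\times M)\subset\supp u .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The compact set in (c) and (d) expresses stability under a slight
shrinking of $Q$. The necessity of the usual GCC requires a similar
precaution. If $\ovl Q$ misses a web over an interval containing $[0,T]$, then
Theorem~\ref{support} gives a nonzero solution that vanishes on all of $Q$.
\item The proof of the second part of Theorem~\ref{support} has two steps. We
first thicken a web, which may be very irregular, into an open family of
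segments whose endpoints are hidden inside the family. We then fill this
family with Gaussian beams carrying random coefficients, and multiply their
sum by a positive function to obtain an exact solution.
\item Several ideas come from elsewhere. The duality between weights and webs
follows the pattern of the local maximum principle for plurisubharmonic hulls;
see \cite{HL} for related classes of functions. The use of two-sided segments
is close to the game of R.~V.~Kohn and S.~Serfaty \cite{KS}. The pinwheel
imitates L.~Tartar's four-point configuration \cite{Tartar}. Layers of
increasing frequency and decreasing amplitude are standard in nonuniqueness
constructions \cite{H75,AB}. Identity \eqref{parts} below is an instance of
M.~Gromov's algebraic solution of underdetermined linear equations
\cite[Section 2.3.8]{Gromov}.
\end{enumerate}
\end{remark}

\subsection{Consequences}

\subsubsection{Controllability}

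The duality between observability and controllability \cite{Lions} turns
Theorem~\ref{main} into a statement about the equation
\begin{equation}\label{control}
\square y+Vy=\mathbf 1_{Q'}f,\qquad f\in L^2((0,T)\times M).
\end{equation}

\begin{corollary}
If $(Q,T)$ satisfies the $w$-GCC, there is a compact set $Q'\subset Q$ such
that \eqref{control} is exactly controllable in $H^1(M)\times L^2(M)$ in time
$T$ for every bounded $V$. Otherwise, for each compact set $Q'\subset Q$ there
is a smooth real $V$ for which \eqref{control} is not even approximately
controllable in time $T$.
\end{corollary}

\subsubsection{Fixed domains and large times}

\begin{corollary}\label{cor:convex}
Let $\omega\subset M$ be open. The statements of Theorem~\ref{main} hold for
$Q=(0,T)\times\omega$ and some $T>0$ if and only if there is $f\in C^\infty(M)$
whose Hessian is positive definite at every point of $M\setminus\omega$.
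\end{corollary}

A strictly convex function is the standing assumption of the Riemannian
Carleman method \cite{LTY}. The corollary shows that this assumption cannot be
weakened.

\section{Proofs}

\subsection{Thickening of a web}

Throughout this subsection, $F$, $U$, $I$, and $J$ are as in the second part of
Theorem~\ref{support}.

\begin{proposition}\label{thick}
There are a constant $c_0>0$ and a Lipschitz function
$\Psi:\R\times M\to[0,1]$, compactly supported in $U$ and positive on
$F\cap(I\times M)$, with the following property. Every point $z$ with
$\Psi(z)>0$ lies on a segment along which $\Psi\geq\Psi(z)$, and each endpoint
of this segment lies either in $\{\Psi\geq c_0\}$ or at distance at least $c_0$
from $I\times M$.
\end{proposition}

Choose compact intervals $I_1,I_2\subset J$ such that $I$ lies in the interior
of $I_1$, and $I_1$ in the interior of $I_2$. Set $F_2=F\cap(I_2\times M)$.

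We replace each point of $F_2$ by a small body, elongated in time, whose width
is a convex function of time. Near each of its two tips, the body is close to
a paraboloid inscribed in a light cone.

The parameters are chosen in the following order: $C$ large, $r$ small,
$\kappa_0$ small, $D$ large, and $\eta_0$ small. Let $H$ be a smooth concave
function with $H(a)=r-|a|$ for $|a|\geq r/2$, such that $H\leq r$ and
$|H''|=O(1/r)$. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ for
$a\leq-r/2$ and to $1$ for $a\geq r/2$. For $X=(t,x)$ and $Y=(s,y)$, with
$s\in I_2$ and $\rho=\dist(x,y)$ less than half the injectivity radius, set
$a=t-s$ and
\begin{gather*}
\Theta(X,Y)=H(a)+\eta-\frac\kappa2-\frac{\rho^2}{2\kappa},\\
\kappa=\kappa_0e^{Cs},\qquad
\eta=\eta_0\big(e^{Ds}\vartheta(a)+e^{-Ds}\vartheta(-a)\big).
\end{gather*}
We have $\Theta(Y,Y)>0$. Moreover, $\Theta\geq0$ implies $|a|\leq2r$ and
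$\rho^2\leq4\kappa r$.

\begin{lemma}\label{coupling}
The parameters can be chosen so that the following holds whenever
$\Theta(X,Y)=0$. Let $v=(1,e)$ be a null vector at $Y$ with
$d_Y\Theta\cdot v=0$. Then $|\p_t\Theta|<|d_x\Theta|$, and there is a null
vector $v'$ at $X$, with $|v'|\leq3$, such that
\[
d_X\Theta\cdot v'=0,\qquad\Hess\Theta\big((v',v),(v',v)\big)\geq c .
\]
Here $c>0$ may depend on $(X,Y)$, but not on $v$.
\end{lemma}

\begin{proof}
Identify $T_xM$ with $T_yM$ by parallel transport. Put
\[
Z=\exp_y^{-1}x,\quad z=Z/\kappa,\quad\zeta=|z|,\quad m=\zeta^2-1,\quad
\sigma=H'(a)+\p_a\eta,\quad\eps=\p_s\eta+\tfrac12C\kappa m,
\]
where $\eta$ is viewed as a function of $(s,a)$. Then $d_X\Theta=(\sigma,-z)$,
and the hypothesis on $v$ reads
\begin{equation}\label{tanF}
z\cdot e=\sigma-\eps .
\end{equation}
The equality $\Theta=0$ gives $\kappa(m+2)=2(H+\eta)$. In particular,
$\kappa m\leq4r$. Below, $o(1)$ denotes a quantity that is small when $r$ and
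$\kappa_0/r$ are small, $C$ being fixed and $\eta_0$ being chosen last.

We first check that $m>0$ and $\zeta>|\sigma|$.
\begin{itemize}
\item If $|a|<r/2$, then $\kappa m\geq r/2$. Hence $\zeta$ is large, whereas
$|\sigma|\leq2$.
\item If $a\geq r/2$, then $\sigma=-1$ and $\p_s\eta=D\eta$. By \eqref{tanF},
$\zeta\geq1+D\eta+C\kappa m/2$. If we had $\zeta\leq1$, this would give
$1-\zeta<C\kappa(1-\zeta)$, which is impossible since $C\kappa<1$.
\item If $a\leq-r/2$, then $\sigma=1$ and $\p_s\eta=-D\eta$. By \eqref{tanF},
$\zeta\geq1+D\eta-C\kappa m/2$, which again excludes $\zeta\leq1$.
\end{itemize}
In all cases, $\zeta^2-\sigma^2=(1+o(1))m$.

Write $e=\cos\theta\,z/\zeta+\sin\theta\,\nu$, with $\theta\in[0,\pi]$ and $\nu$
a unit vector orthogonal to $z$. Define $\hat\theta\in(0,\pi)$ by
$\zeta\cos\hat\theta=\sigma$, and set
\[
\hat e=\cos\hat\theta\,z/\zeta+\sin\hat\theta\,\nu,\qquad
\beta=\cos(\theta-\hat\theta)+C\kappa\sigma,\qquad
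v'=\beta(1,\hat e),\qquad w=\beta\hat e-e .
\]
Then $d_X\Theta\cdot v'=0$. The choice of $\beta$ makes $w-CZ$ orthogonal to
$\hat e$, and
\begin{equation}\label{mismatch}
|w-CZ|=\big|C\kappa\zeta\sin\hat\theta-\sin(\theta-\hat\theta)\big| .
\end{equation}

Move $X$ and $Y$ along the geodesics with velocities $v'$ and $v$. The first
and second variation formulas give
\[
(\rho^2/2)'=Z\cdot w,\qquad(\rho^2/2)''=|w|^2+E,\qquad
|E|\leq C_0\rho^2(\sin^2\theta+\sin^2\hat\theta),
\]
where $C_0$ depends only on $M$. The last bound holds because only the
components of the velocities orthogonal to $Z$ interact with the curvature.
Using $\kappa'=C\kappa$ and completing the square, we obtain
\begin{equation}\label{second}
\Theta''=\tfrac12C^2\kappa m-\frac{|w-CZ|^2}\kappa-\frac E\kappa
+H''(a)(\beta-1)^2+\eta'' .
\end{equation}
If $|a|\geq r/2$, the last two terms add up to $D^2\eta$. We distinguish two
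cases.

\begin{description}
\item[Case 1: $|\p_s\eta|\leq\kappa^2m$.] For small $\eta_0$, this includes all
points with $|a|<r/2$. Here $\eps=(1+o(1))C\kappa m/2$, so that $\eps=o(1)$ and
$\eps=o(1)m$. Consequently, $\zeta^2-\xi^2=(1+o(1))m$ for all $\xi$ between
$\sigma-\eps$ and $\sigma$. The mean value theorem for
$\xi\mapsto\arccos(\xi/\zeta)$ gives
\[
\theta-\hat\theta=(1+o(1))\frac{\eps}{\sqrt m}
=\big(\tfrac12+o(1)\big)C\kappa\sqrt m=o(1).
\]
By \eqref{mismatch}, $|w-CZ|^2=(\frac14+o(1))C^2\kappa^2m$. We also have
$|E|\leq3C_0\kappa^2m$ and $\beta-1=O(C\kappa)$. If $|a|<r/2$, the last two
terms of \eqref{second} are therefore $O(C^2\kappa^2/r)+O(\eta_0)$, which is
$o(1)\kappa m$. If $|a|\geq r/2$, their sum is positive. Hence
\[
\Theta''\geq\big(\tfrac14C^2-3C_0-o(1)\big)\kappa m\geq\kappa m
\]
once $C$ is large.

\item[Case 2: $|a|\geq r/2$ and $m<D\eta/\kappa^2$.] Then $\sigma=\pm1$ and
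$m+|\eps|=O(D\eta/\kappa^2)$, which is small. Both $\cos\theta$ and
$\cos\hat\theta$ are within $O(m+|\eps|)$ of $\sigma$. Hence $|w-CZ|^2$ and
$|E|$ are $O(D\eta/\kappa^2)$, with constants independent of $D$. Thus
\[
\Theta''\geq D^2\eta-O(D\eta/\kappa^3)\geq\tfrac12D^2\eta
\]
once $D$ is large in terms of $\kappa_0$.
\end{description}
In both cases $\beta=1+o(1)$, so that $v'$ is null and $|v'|\leq3$.
\end{proof}

Let
\[
W=\{X\ \mid\ \Theta(X,Y)>0\text{ for some }Y\in F_2\}.
\]
This is an open neighborhood of $F_2$, and $\ovl W\subset U$ if $r$ is small.
Set $\mathcal H_0=W\cup((\R\setminus I_1)\times M)$. Define $\mathcal H_{n+1}$ by
adding to $\mathcal H_n$ the interior points of all segments that are contained
in $U$ and have both endpoints in $\mathcal H_n$. These sets are open. Let
$\mathcal H$ be their union.

\begin{lemma}\label{hull}
We have $\ovl W\subset\mathcal H$.
\end{lemma}

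\begin{proof}
Let $G$ be the complement of $\mathcal H$, and suppose that $X\in G\cap\ovl W$.
Since $G\cap W=\emptyset$, we have $\Theta\leq0$ on $G\times F_2$. By
compactness, $\Theta(X,Y)=0$ for some $Y\in F_2$. The time coordinate of $X$
lies in $I_1$, so that $F_2$ and $F$ agree near $Y$ if $r$ is small.

Use normal coordinates centered at $X$ and at $Y$. We apply the theorem on
sums \cite[Theorem 3.2]{CIL} to the zero functions on the locally compact sets
$G$ and $F$. For each $\delta>0$, it provides symmetric forms $A$ and $B$ with
\begin{equation}\label{sums}
A(h,h)+B(k,k)\leq-\Hess\Theta\big((h,k),(h,k)\big)+\delta(|h|^2+|k|^2).
\end{equation}
It also provides sequences $(X_n,p_n,A_n)\to(X,-d_X\Theta,A)$ and
$(Y_n,q_n,B_n)\to(Y,-d_Y\Theta,B)$, with $X_n\in G$ and $Y_n\in F$, such that
\begin{align}
p_n\cdot h+\tfrac12A_n(h,h)&\geq o(|h|^2)\quad\text{if }X_n+h\in G,\label{jetG}\\
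q_n\cdot k+\tfrac12B_n(k,k)&\geq o(|k|^2)\quad\text{if }Y_n+k\in F.\label{jetF}
\end{align}
The Christoffel symbols at $X_n$ and $Y_n$ tend to zero.

By \eqref{jetF}, the function $-q_n\cdot k-\frac12B_n(k,k)-|k|^2/n$ has a local
maximum on $F$ at $Y_n$. Apply \eqref{tangent} and pass to the limit along a
subsequence. We find a null vector $v=(1,e)$ at $Y$ with $d_Y\Theta\cdot v=0$
and $B(v,v)\geq0$.

Let $v'$ be given by Lemma~\ref{coupling}. Since $|\p_t\Theta|<|d_x\Theta|$, the
hyperplane $\ker d_X\Theta$ is transverse to the null cone. Thus there are null
vectors $v_n'\to v'$ at $X_n$ with $p_n\cdot v'_n=0$. Suppose that
$A(v',v')<0$. For large $n$, \eqref{jetG} then shows that both endpoints of a
short segment centered at $X_n$ and tangent to $v_n'$ lie outside $G$. This
segment is contained in $U$, so $X_n\in\mathcal H$, which is false. Therefore
$A(v',v')\geq0$.

Now \eqref{sums} gives $0\leq-c+11\delta$. This is a contradiction for small
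$\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thick}]
A segment is described by two times and a point of the unit tangent bundle of
$M$. The segments thus form a manifold $\mathcal S$, which we equip with the
product distance. Call an open set $\mathcal O\subset\mathcal S$
\emph{admissible} if $\ovl{\mathcal O}$ is compact, if its segments are
contained in $U$, and if each endpoint of each segment of $\ovl{\mathcal O}$
lies either in $\mathcal H_0$ or on a segment of $\mathcal O$.

We claim that every compact set $L\subset\mathcal H_n\cap(I_1\times M)$ is
covered by the segments of an admissible set. For $n=0$, use short segments
contained in $W$. For $n\geq1$, each point of $L\setminus\mathcal H_{n-1}$ is
interior to a segment in $U$ with endpoints in $\mathcal H_{n-1}$. The segments
of a small compact neighborhood of this segment have the same properties, and
those of its interior cover a neighborhood of the point. Each other point of
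$L$ has a compact neighborhood in $\mathcal H_{n-1}$. Extract a finite
subcover. The endpoints of the selected segments, together with the selected
neighborhoods of points, form a compact subset of $\mathcal H_{n-1}$. Applying
the induction hypothesis to its intersection with $I_1\times M$ proves the
claim.

By Lemma~\ref{hull}, the claim applies to $L=\ovl W\cap(I_1\times M)$. For the
resulting set $\mathcal O$, every endpoint of a segment of $\ovl{\mathcal O}$
that belongs to $I_1\times M$ lies on a segment of $\mathcal O$. Define
\[
\Psi(z)=\max\big\{\min\big(1,\dist(\gamma,\mathcal S\setminus\mathcal O)\big)
\ \mid\ \gamma\in\mathcal S,\ z\in\gamma\big\}.
\]
If $z\in\gamma\in\mathcal O$ and $z'$ is close to $z$, there is a segment
through $z'$ at distance $O(\dist(z,z'))$ from $\gamma$. Hence $\Psi$ is
Lipschitz. It is positive exactly on the union of the segments of $\mathcal O$,
and $\Psi\geq\Psi(z)$ along a maximizing segment. Finally, the endpoints of
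segments of $\ovl{\mathcal O}$ that belong to $I_1\times M$ form a compact set
on which $\Psi>0$. This gives $c_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{support}}

\subsubsection{Supports are webs}

We recall H\"ormander's theorem \cite[Theorem 28.3.4]{H4} in the present
setting. Let $u\in H^1_{\rm loc}$ solve $\square u+Vu=0$, with $V$ bounded.
Suppose that $d\chi(z)\neq0$ and that $\Hess\chi(v,v)>0$ for all null vectors
$v$ at $z$ with $d\chi\cdot v=0$. If $u$ vanishes on $\{\chi>\chi(z)\}$ near $z$,
then $u$ vanishes near $z$.

The stated assumption implies strong pseudoconvexity. Indeed, the condition at
the complex covectors $\xi+i\tau\,d\chi$ is void unless $d\chi$ is null and $\xi$
is a multiple of it. In that case it follows from the condition at real
covectors.

Suppose now that $\chi$ is strictly ray-convex at $z\in S=\supp u$, and that
$\chi_{|S}$ has a local maximum at $z$. After subtracting a small multiple of
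$\dist(\cdot,z)^2$, we may assume that the maximum is strict and that the
Hessian is nondegenerate. For every small linear function $\ell$ in local
coordinates, $(\chi+\ell)_{|S}$ has a local maximum at a point $z_\ell$, and
$z_\ell\to z$ as $\ell\to0$. By H\"ormander's theorem, $z_\ell$ must be a
critical point of $\chi+\ell$. By the inverse function theorem, the points
$z_\ell$ cover a neighborhood of $z$. Thus $z$ is interior to $S$, and $\chi$
has an unconstrained local maximum there. This contradicts strict
ray-convexity.

\subsubsection{An approximate solution}

We turn to the second part. Let $\Psi$ be given by Proposition~\ref{thick}. From
now on we work on $I\times M$. Set $\Lambda=e^{-1/\Psi}$, with $\Lambda=0$ where
$\Psi=0$.

Let $k=d+3$, and let $\sigma$ now denote the exponent given by
Lemma~\ref{beams} for this value of $k$. For a large number $\mu_0$ and for
$n\geq0$, put
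\[
\mu_n=\mu_0\,4^{n/\sigma},\qquad
L_n=\{z\in I\times M\ \mid\ 2^{-n-1}\leq\Psi(z)\leq2^{-n}\}.
\]
In what follows, exponents denoted by $C$ or $C_\alpha$ do not depend on $n$ or
$\mu_0$. On balls of radius $4^{-n}\mu_0^{-\sigma}$ centered in $L_n$, the
function $\Lambda$ varies by a bounded factor.

Choose a $\mu_n^{-P}$-net $(z_{nj})_j$ of $L_n$, with $O(\mu_n^{(d+1)P})$
points, where $P$ is a large fixed number. Let $\gamma_{nj}$ be the segment
through $z_{nj}$ given by Proposition~\ref{thick}. Lemma~\ref{beams}, with
$\mu=\mu_n$, provides real free waves $v_{njl}$ concentrated along the ray that
carries $\gamma_{nj}$. We take their Cauchy jets of order $k$ at $z_{nj}$ to be
the canonical basis, indexed by $l$. For $P$ large, their Cauchy jets at any
point within distance $\mu_n^{-P}$ of $z_{nj}$ form a matrix close to the
identity.

Let $\chi_{nj}$ be the product of two cutoff functions. The first equals $1$
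where the spatial distance to the ray is at most $\mu_n^{-\sigma}$, and $0$ where
it is at least $2\mu_n^{-\sigma}$. The second depends only on $t$. It equals $1$
within $c_1/2$ of the time interval of $\gamma_{nj}$, and $0$ beyond $c_1$. We
fix $c_1$ small in terms of $c_0$ and of the Lipschitz constant of $\Psi$. Then,
for large $\mu_0$, the following holds in $I\times M$.
\begin{itemize}
\item The part of $\supp\chi_{nj}$ that lies beyond the time interval of
$\gamma_{nj}$ is contained in $\{\Psi\geq c_0/2\}$.
\item On the rest of $\supp\chi_{nj}$, we have
$\Psi\geq\Psi(z_{nj})-O(\mu_0^{-\sigma}4^{-n})$, and hence
$1/\Psi\leq1/\Psi(z_{nj})+1$.
\end{itemize}
In particular, $\supp\chi_{nj}\subset\{\Psi>0\}$, and
$\Lambda(z_{nj})=O(\Lambda)$ on this support. Define
\[
u_0=\sum_{n,j,l}\xi_{njl}\,\Lambda(z_{nj})\,\chi_{nj}\,v_{njl},
\]
where the $\xi_{njl}$ are independent random variables, uniform on $[-1,1]$.

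The series converges in $C^\infty(I\times M)$, because
$\Lambda(z_{nj})\leq e^{-2^n}$. If $z\in L_n$ and $n'\geq n+3$, we even have
$\Lambda(z_{n'j})\leq e^{-2^{n'-1}}\Lambda(z)$. Therefore, for all values of the
coefficients,
\begin{equation}\label{upper}
|\p^\alpha u_0|\leq\mu_n^{C_\alpha}\Lambda\quad\text{on }L_n,
\end{equation}
up to a constant factor depending only on $\alpha$.

At a point of $L_n$ where $\Psi<c_0/2$, the time cutoffs play no role, and only
indices $n'\geq n-2$ contribute. There, the commutator of $\square$ with
$\chi_{n'j}$ acts only where $v_{n'jl}$ and its derivatives are
$O(\mu_{n'}^{-\infty})$. Since $\Psi$ and $\Lambda$ are bounded below on
$\{\Psi\geq c_0/2\}$, we obtain, for all $\alpha$ and $A$,
\begin{equation}\label{error}
|\p^\alpha\square u_0|\leq C_{\alpha,A,\mu_0}\,\Psi^A\Lambda
\quad\text{on }I\times M .
\end{equation}

\subsubsection{Choice of the coefficients}

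Let $N$ be the vector field defined by $Nb=\langle db,du_0\rangle$.

\begin{lemma}\label{generic}
For $\mu_0$ large, there are coefficients $\xi_{njl}$ and constants $c,A>0$ such
that, on $\{\Psi>0\}$,
\[
|u_0|+|du_0|\geq c\,\Psi^A\Lambda,\qquad
\sum_{i=0}^k\Lambda^{-i-1}|N^iu_0|\geq c\,\Psi^A .
\]
\end{lemma}

\begin{proof}
Fix $z\in L_n$ and a net point $z_{nj}$ within distance $\mu_n^{-P}$ of $z$.
Condition on all coefficients other than the $\xi_{njl}$ with this $n$ and
this $j$. Near $z$, the function $u_0/\Lambda(z)$ is then the sum of a fixed
function and a random free wave. The Cauchy jet of that wave at $z$ has a
bounded density, supported in a bounded set. The bounds are uniform in $z$ and
$n$.

The Cauchy jet contains the value and all first derivatives. Hence
$|u_0|+|du_0|\leq\eps\Lambda$ holds at $z$ with probability $O(\eps^{d+2})$. We
apply this on a net of $L_n$ of mesh $\eps\mu_n^{-C}$, and use \eqref{upper}.
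The probability that the inequality holds somewhere in $L_n$ is then
$O(\mu_n^C\eps)$, since $L_n$ lies in a manifold of dimension $d+1$. Choose
$\eps=\eps_n$, a fixed negative power of $\mu_n$, so that this probability is
$O(1/\mu_n)$.

For $i\geq2$, induction shows that
\begin{equation}\label{top}
N^iu_0=2\,\p^iu_0(N,\dots,N)+R_i,
\end{equation}
where $R_i$ involves only derivatives of $u_0$ of order less than $i$. For a
free wave, the derivatives of order at most $i$ at $z$ are determined by the
Cauchy derivatives of order at most $i$. If we vary only the Cauchy derivatives
of order $i$, the tensor $\p^iu_0(z)$ varies by an arbitrary symmetric tensor
that is trace-free for the Lorentzian metric. These tensors include the $i$-th
powers of null covectors, and some null covector of unit length has a pairing
with $N$ of size comparable to $|du_0|$.

Thus, when the Cauchy derivatives of lower order are fixed, the expression
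$\Lambda^{-i-1}N^iu_0$ at $z$ is an affine function of those of order $i$. Its
gradient is bounded below by a constant times $(|du_0|/\Lambda)^i$. We integrate
successively over the orders $k,k-1,\dots,2$, of which there are $d+2$. The
event
\[
|du_0|\geq\tfrac12\eps_n\Lambda,\qquad
|N^iu_0|\leq\eps'\Lambda^{i+1}\quad(2\leq i\leq k)
\]
therefore has probability $O\big((\eps'\eps_n^{-k})^{d+2}\big)$ at $z$. The same
is true if the constants in its definition are changed by bounded factors. A
net of mesh $\eps'\mu_n^{-C}$ shows that the event occurs somewhere in $L_n$
with probability $O(\mu_n^C\eps')$. Choose $\eps'=\eps_n'$, a fixed negative
power of $\mu_n$, so that this probability is $O(1/\mu_n)$.

The sum of all these probabilities is $O(1/\mu_0)$. For large $\mu_0$, there are
thus coefficients for which none of the events occurs. At each point of $L_n$
we then have $|u_0|+|du_0|>\eps_n\Lambda$. Moreover, either
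$|u_0|\geq\eps_n\Lambda/2$, or $|N^iu_0|>\eps_n'\Lambda^{i+1}$ for some $i$.
Since $\mu_n$ is comparable to a fixed negative power of $\Psi$ on $L_n$, the
lemma follows.
\end{proof}

\subsubsection{An exact solution}

Fix such coefficients. We look for a solution of the form $u=e^bu_0$. We have
\begin{equation}\label{gauge}
\square(e^bu_0)=e^b\big(\square u_0+2Nb+(\square b+\langle db,db\rangle)u_0\big).
\end{equation}
It is therefore enough to make $\square u_0+2Nb$ a smooth multiple of $u_0$.

On $\{\Psi>0\}$, set
\[
\varpi=(u_0^2+|du_0|^2)^{1/2},\qquad
S=\sum_{i=0}^k\varpi^{-2i-2}(N^iu_0)^2,\qquad
h_i=\frac{\varpi^{-2i-2}\,N^iu_0}{S}\,\square u_0 .
\]
These functions are smooth by Lemma~\ref{generic}, and
$\square u_0=\sum_ih_iN^iu_0$. The Leibniz rule gives
\begin{equation}\label{parts}
h_iN^iu_0=N\Big(\sum_{j=0}^{i-1}(-1)^j(N^jh_i)\,N^{i-1-j}u_0\Big)
+(-1)^i(N^ih_i)\,u_0 .
\end{equation}
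Consequently, $\square u_0+2Nb=b_1u_0$, where
\[
b=-\frac12\sum_{i=1}^k\sum_{j=0}^{i-1}(-1)^j(N^jh_i)\,N^{i-1-j}u_0,\qquad
b_1=\sum_{i=0}^k(-1)^iN^ih_i .
\]

It remains to control these functions as $\Psi\to0$. Say that a function has
\emph{order} $i$ if each of its derivatives is $O(\Psi^{-A}\Lambda^i)$ for some
$A$. Say that it is \emph{negligible of order} $i$ if each of its derivatives
is $O(\Psi^A\Lambda^i)$ for every $A$. By \eqref{upper} and
Lemma~\ref{generic}:
\begin{itemize}
\item $u_0$ and $\varpi$ have order $1$, and $1/\varpi$ has order $-1$;
\item the operator $N$ raises the order by one;
\item $1/S$ has order $0$.
\end{itemize}
By \eqref{error}, $\square u_0$ is negligible of order $1$. Hence $h_i$ is
negligible of order $-i$, and $b$ and $b_1$ are negligible of order $0$. Since
$\Psi$ is Lipschitz, the extensions of $b$ and $b_1$ by zero are smooth on
$I\times M$. By \eqref{gauge}, the real smooth functions
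\[
u=e^bu_0,\qquad V=-\big(b_1+\square b+\langle db,db\rangle\big)
\]
satisfy $\square u+Vu=0$. They are supported in $\supp\Psi\subset U$. Finally,
$u$ and $du$ have no common zero in $\{\Psi>0\}$, and this set contains
$F\cap(I\times M)$. Theorem~\ref{support} is proven. \qed

\subsection{Proof of Theorem~\ref{main}}

\paragraph{(b) implies (a).}
Suppose that a web $F$ misses $Q$. By Remark~\ref{rem:web}, it meets
$\{t=T/2\}$. The maximum of the weight on the compact set $\ovl F\subset K$ is
thus positive. It is attained at a time in $(0,T)$, which contradicts
Definition~\ref{def:web}.

\paragraph{(a) implies (b).}
We prove slightly more. Let $K^*=([0,T]\times M)\setminus Q$. Let $\mathcal A$
be the set of smooth functions on $[0,T]\times M$ that are strictly ray-convex
on $K^*$ and negative for $t=0$ and $t=T$. We show that
\begin{equation}\label{strong}
\text{some }\varphi\in\mathcal A\text{ is positive on }\{T/2\}\times M .
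\end{equation}

The set $\mathcal A$ contains $t^2-2T^2$. It is stable under multiplication by
positive constants and under addition of functions in $C_c^\infty(Q)$. It is
also stable under the regularized maximum
\[
\max\nolimits_\eps(\varphi_1,\varphi_2)
=\tfrac12\big(\varphi_1+\varphi_2+\varrho_\eps(\varphi_1-\varphi_2)\big)
\]
for small $\eps$. Here $\varrho_\eps$ is smooth and convex, and
$\varrho_\eps(s)=|s|$ for $|s|\geq\eps$. Define
\[
F=\{z\in K^*\cap((0,T)\times M)\ \mid\ \varphi(z)\leq0\text{ for all }
\varphi\in\mathcal A\}.
\]
Taking finitely many regularized maxima, we see that on any compact subset of
$(K^*\setminus F)\cap((0,T)\times M)$ some element of $\mathcal A$ is positive.
If $F$ is empty, we apply this to $K^*\cap\{t=T/2\}$. Adding a large
nonnegative function in $C_c^\infty(Q)$ then gives \eqref{strong}.

By (a), it remains to show that $F$ is a web if it is nonempty. Suppose that
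$\chi$ is strictly ray-convex at $z\in F$ and that $\chi_{|F}$ has a local
maximum at $z$. Subtract a small multiple of $\dist(\cdot,z)^2$, and add a
constant. We may then assume that $\chi$ is strictly ray-convex on a closed
ball $B\subset(0,T)\times M$ centered at $z$, that $\chi(z)>0$, and that
$\chi<-\delta$ on $F\cap\p B$ for some $\delta>0$.

Choose $\varphi_1\in\mathcal A$ with $\varphi_1>\chi$ on the compact set
$K^*\cap\p B\cap\{\chi\geq-\delta\}$. Let $\varphi_2>-\delta$ be a small positive
multiple of $t^2-2T^2$. The function $\max_\eps(\varphi_1,\varphi_2)$ exceeds
$\chi$ on $K^*\cap\p B$. After adding a function in $C_c^\infty(Q)$, we obtain
$\varphi\in\mathcal A$ with $\varphi>\chi$ on all of $\p B$. For small $\eps$,
the function equal to $\max_\eps(\varphi,\chi)$ in $B$ and to $\varphi$ outside
$B$ belongs to $\mathcal A$. It is positive at $z$, which contradicts $z\in F$.

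\paragraph{(a) implies (c).}
The function in \eqref{strong} is strictly ray-convex outside a compact subset
of $Q$. It is therefore a Carleman weight for some open set $Q_2\Subset Q$.
Thus $(Q_2,T)$ satisfies the $w$-GCC, and in particular the $t$-GCC. Choose an
open set $Q_1$ with $Q_2\Subset Q_1\Subset Q$, and put $Q'=\ovl{Q_1}$.

The main theorem of \cite{LLTT} states that, under the $t$-GCC, inequality
\eqref{obs} holds for free waves with zero mean. It applies here because $Q_2$
stays away from $t=T$. Hence every free wave $v$ satisfies
\begin{equation}\label{free}
\|(v,\p_tv)_{|t=0}\|_{L^2\times H^{-1}}\leq
C\Big(\|v\|_{L^2(Q_2)}+\Big|\int_Mv_{|t=0}\Big|+\Big|\int_M\p_tv_{|t=0}\Big|\Big).
\end{equation}

Suppose that (c) fails. Then there are uniformly bounded potentials $V_n$ and
solutions $u_n$, with data of norm one, such that $u_n\to0$ in $L^2(Q_1)$.
Write $u_n=v_n+w_n$, where $v_n$ is the free wave with the same data. By
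Duhamel's formula, $(w_n)$ is bounded in $H^1((0,T)\times M)$. After extraction,
$(w_n)$ converges in $L^2$, the means of the data converge, and
$V_n\rightharpoonup V$ weakly-$*$. By \eqref{free}, the data converge strongly.
Thus $u_n\to u=v+w$ in $L^2$, where $v$ is free and $w\in H^1$. The limit $u$ is
a nonzero solution of \eqref{wave} that vanishes on $Q_1$.

On $Q_1$ we have $v=-w\in H^1$. Applying \eqref{free} to the difference
quotients of $v$ in time shows that $v$ has finite energy. Hence
$u\in H^1((0,T)\times M)$. By Theorem~\ref{support}, $\supp u$ is a web. It does
not meet $Q_2$, which is a contradiction.

\paragraph{(c) implies (d).} This is immediate.

\paragraph{(d) implies (a).}
Suppose that a web $F$ misses $Q$, and let $Q'\subset Q$ be compact. Choose a
compact interval $I\subset(0,T)$ with $Q'\subset I\times M$. Apply
Theorem~\ref{support} with $U=((0,T)\times M)\setminus Q'$. Extend $V$ smoothly
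to $[0,T]\times M$, and extend $u$ by solving the equation. This gives a
nonzero smooth solution that vanishes on $Q'$. \qed

\subsection{Proof of Corollary~\ref{cor:convex}}

Suppose that $f$ is given. After adding a constant, we may assume that $f>0$.
For small $c>0$, the function $f(x)-c(t-T/2)^2$ is strictly ray-convex over
$M\setminus\omega$. It is a Carleman weight when $T$ is large.

Conversely, let $\varphi$ be as in \eqref{strong}. Let $\beta$ be a smooth convex
function, equal to zero on $(-\infty,0]$, with $\beta'>0$ on $(0,\infty)$. Set
\[
\psi=\beta\circ\varphi,\qquad f(x)=\int_0^T\psi(t,x)\,dt .
\]
The function $\psi$ vanishes near $t=0$ and $t=T$, so that
$\int_0^T\p_t^2\psi\,dt=0$. For a unit vector $e$ at $x\notin\omega$, and
$v_\pm=(\pm1,e)$, we therefore have
\[
\Hess f(e,e)=\frac12\int_0^T\big(\Hess\psi(v_+,v_+)+\Hess\psi(v_-,v_-)\big)\,dt .
\]
The integrand is nonnegative, and it is positive near $t=T/2$. \qed

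\section{Some examples and counter-examples}

\subsection{Observation outside a convex body}

Let $B\subset\R^d$ be a compact convex set with nonempty interior, viewed as a
subset of a large flat torus $M$. Let $R$ be the radius of the smallest ball
containing $B$, and set $Q=(0,T)\times(M\setminus B)$. The $t$-GCC holds exactly
when $T>\diam B$.

\begin{proposition}
The $w$-GCC holds if $T>2R$, and it fails if $T<2R$.
\end{proposition}

\begin{proof}
Let $T>2R$, and let $x_0$ be the center of the smallest ball. For $c<1$ close
to $1$ and small $\delta>0$, the function $|x-x_0|^2-c(t-T/2)^2+\delta$, extended
smoothly to $M$ from a neighborhood of $B$, is a Carleman weight.

Let $T<2R$. A homothety gives a convex body $B'$, contained in the interior of
$B$, with circumradius $R'>T/2$. Take its circumcenter as the origin. It is
classical that $0$ lies in the convex hull of the points where $B'$ touches its
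circumscribed sphere. Thus there are unit vectors $e_i$ and numbers
$\lambda_i>0$ such that $R'e_i\in B'$ and $\sum_i\lambda_ie_i=0$.

List the null vectors $\lambda_i(1,e_i)$ and $\lambda_i(-1,e_i)$ as
$v_1,\dots,v_n$. Their sum is zero. For small $\ell>0$, the points
\[
P_0=(T/2,0),\qquad P_j=P_{j-1}-\ell v_j,
\]
therefore form a closed polygon. Let $S_j$ be the segment that starts at $P_j$,
passes through $P_{j-1}$, and continues until it reaches $t=0$ or $t=T$. The
endpoint $P_j$ is interior to $S_{j+1}$, with indices taken modulo $n$. By
Remark~\ref{rem:web}, the union of the $S_j$ defines a web over $(0,T)$. Its
spatial projection lies within $O(\ell)$ of $B'$, and hence in $B$ for small
$\ell$.
\end{proof}

For an equilateral triangle of side $1$, the critical time is thus $1$ for
time-independent coefficients, and $2/\sqrt3$ for time-dependent potentials.

The example also applies to problems with a boundary. Let $\Omega\subset\R^d$ be
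a bounded convex domain with circumradius $R$, and let $T<2R$. Apply
Theorem~\ref{support} to the web above, constructed over a slightly longer time
interval. We obtain a smooth real potential and a nonzero solution whose
support is a compact subset of $[0,T]\times\Omega$. No measurement on or near
$\p\Omega$ detects it, whatever the boundary condition. Hence the time
$2\min_{x_0}\max_{x\in\ovl\Omega}|x-x_0|$ of the multiplier method \cite{Lions}
cannot be improved for time-dependent potentials.

\subsection{A moving ball}

In \cite[Section 3]{LLTT} it is asked whether a small ball, moving with a
prescribed bound on its speed, can catch all rays. A small patch that travels
slowly along the equator of the sphere is shown there to do so. For webs, the
answer is negative on every manifold.

\begin{proposition}
Let $c<1$ and $A>0$. There is $\eps>0$ with the following property. Let
$x(\cdot)$ be a $C^2$ path in $M$, with speed at most $c$ and acceleration at
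most $A$. Then, for every $T>0$, there are a smooth real potential and a nonzero
smooth solution of \eqref{wave} that vanishes on
$\{(t,x)\in[0,T]\times M\mid\dist(x,x(t))\leq\eps\}$.
\end{proposition}

\begin{proof}
Extend the path to a slightly larger open interval $J$, and set
\[
F=\{(t,x)\in J\times M\ \mid\ \dist(x,x(t))\geq2\eps\}.
\]
At a boundary point of $F$, let $Z=\exp_{x(t)}^{-1}x$, and identify tangent
spaces by parallel transport. Since $d\geq2$ and $|\dot x|<1$, there is a unit
vector $e$ with $Z\cdot(e-\dot x)=0$. Along the ray with direction $(1,e)$, the
function $\frac12\dist(x,x(t))^2$ has a vanishing first derivative. Its second
derivative is $|e-\dot x|^2+O(\eps^2+\eps A)$, which is positive for small
$\eps$. Every point of $F$ is therefore interior to a segment in $F$. Thus $F$
is a web, and Theorem~\ref{support} applies.
\end{proof}

\subsection{Open questions}

We have not treated reflections at a boundary, and our thickening argument uses
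the invariance of the metric under time translations. We expect
Theorem~\ref{main} to remain true on manifolds with boundary, with webs built
from generalized rays, and for time-dependent metrics. We do not know a proof
in either case.

\appendix
\section{Free waves with a prescribed jet}

In local coordinates $(t,x)$, the \emph{Cauchy jet of order $k$} of a function
$v$ at a point $z$ is the family of the derivatives $\p^\alpha v(z)$ with
$|\alpha|\leq k$ that contain at most one time derivative. In the next lemma we
use normal coordinates on $M$.

\begin{lemma}\label{beams}
Fix $k$ and a bounded interval $J$. There is $\sigma\in(0,1/3)$ with the
following property. Let $t\mapsto(t,x(t))$ be a ray, let $z$ be one of its
points in $J\times M$, and let $\mu$ be large. Every real Cauchy jet of order
$k$ at $z$, of norm at most one, is the jet of a real solution of
$\square v=0$ such that, for all $\alpha$ and $A$,
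\begin{align*}
|\p^\alpha v|&\leq C_\alpha\mu^{|\alpha|+1}&&\text{on }J\times M,\\
|\p^\alpha v|&\leq C_{\alpha,A}\mu^{-A}&&\text{where }t\in J\text{ and }
\dist(x,x(t))\geq\mu^{-\sigma}.
\end{align*}
The constants do not depend on the ray or on $z$.
\end{lemma}

\begin{proof}
Let $\xi_0$ be the unit covector that gives the direction of the ray at $z$. For
$\xi$ near $\xi_0$, put $\zeta=(-|\xi|,\xi)$, and let $(t,x_\xi(t))$ be the ray
through $z$ with direction $\xi/|\xi|$. We use the Gaussian beams of
J.~Ralston \cite{Ralston}, constructed to infinite order and corrected by
$O(\mu^{-\infty})$ by means of energy estimates. They are exact free waves
$b_\xi$ that satisfy, uniformly in all parameters,
\begin{gather*}
|\p^\alpha b_\xi|\leq C_\alpha\mu^{|\alpha|}e^{-c\mu\dist(x,x_\xi(t))^2}
+O(\mu^{-\infty})\quad\text{on }J\times M,\\
\p^\alpha b_\xi(z)=(i\mu)^{|\alpha|}\big(\zeta^\alpha+O(1/\mu)\big).
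\end{gather*}

Let $\alpha$ run over the indices of the Cauchy jet. The functions
$\xi\mapsto\zeta^\alpha$ are analytic near $\xi_0$. They are linearly
independent, because $|\xi|$ is not locally a rational function when $d\geq2$.
Their Taylor polynomials of some degree $m$ at $\xi_0$ are therefore linearly
independent. For small $\theta$, it follows that
\[
\sup_{|\xi-\xi_0|\leq\theta}\Big|\sum_\alpha a_\alpha\zeta^\alpha\Big|
\geq c\,\theta^m|a|\qquad\text{for all }a=(a_\alpha).
\]
By rotation invariance, $m$ and $c$ do not depend on $\xi_0$. By duality, every
vector $y=(y_\alpha)$ can be written as $y_\alpha=\int\zeta^\alpha\,d\nu(\xi)$,
where $\nu$ is a complex measure on the ball $\{|\xi-\xi_0|\leq\theta\}$ with
total variation $O(\theta^{-m}|y|)$.

Take $\sigma=1/(2m+4)$ and $\theta=c'\mu^{-\sigma}$, with $c'$ so small that
$\dist(x_\xi(t),x(t))\leq\mu^{-\sigma}/2$ on $J$ for all $\xi$ in this ball. The
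wave $\int b_\xi\,d\nu(\xi)$ has Cauchy jet
\[
(i\mu)^{|\alpha|}\big(y_\alpha+O(\mu^{-1/2}|y|)\big).
\]
Iterating to remove the error, we realize any jet of norm at most one exactly,
with a measure of total variation $O(\mu^{1/2})$. The real part of the
resulting wave has the required properties.
\end{proof}

\end{document}
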